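\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\sph}{\mathrm{sp}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Free energy in spin glasses and perceptrons\\ with bi-orthogonally invariant disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain a Parisi-type formula, valid at all temperatures, for the free energy of several species of spins that interact through independent Haar orthogonal matrices. As special cases, this determines the free energy of the Ising perceptron with bi-orthogonally invariant patterns, the free energy of bipartite spin glasses with an arbitrary distribution of singular values, and the asymptotic $\ell_\infty\to\ell_1$ norm of a random orthogonal matrix. The proof applies Panchenko's synchronization mechanism to the overlaps in the singular subspaces of the disorder.
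\end{abstract}

\section{Introduction}

Panchenko showed in \cite{PPotts,PVec} that a small perturbation forces the matrix of overlaps in a model with vector spins to be a monotone function of one ultrametric variable, and he used this to compute the free energy for convex Gaussian Hamiltonians. In this paper, we will use the same mechanism in models that are neither convex nor Gaussian. The interaction matrix will have prescribed singular values and independent, uniformly distributed left and right singular vectors. Such matrices were proposed as a model of correlated patterns in the perceptron by Kabashima \cite{Kab} and Shinzato and Kabashima \cite{ShK}, who studied them by the replica method. To our knowledge, for Ising weights even the existence of the limiting free energy has been open.

We begin with a general model. Fix $\kappa\geq 1$ and a finite set of labels $s$. Each label comes with a weight $\rho_s>0$, a non-empty set $I_s\subseteq\{1,\ldots,\kappa\}$ and a symmetric matrix $M_s$ indexed by $I_s$. Every $i\leq N$ is given a label $s(i)$, and the proportion of indices with label $s$ converges to $\rho_s$. The species $k\leq\kappa$ lives on the indices $i$ such that $k\in I_{s(i)}$. We denote their number by $N_k$ and assume that
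\[
\alpha_k=\lim_{N\to\infty}\frac{N_k}{N}=\sum_{s:\,k\in I_s}\rho_s>0 .
\]
Let $O_k$ be independent Haar orthogonal matrices of size $N_k$. Given a configuration $\sigma=(\sigma(k))_{k\leq\kappa}$ with $\sigma(k)\in\R^{N_k}$, let $x(k)=O_k\sigma(k)$ and $x_i=(x_i(k))_{k\in I_{s(i)}}$. The Hamiltonian is
\begin{equation}\label{H}
H_N(\sigma)=\frac12\sum_{i\leq N}x_i\cdot M_{s(i)}x_i .
\end{equation}
Given finitely supported probability measures $\mu_k$ on $\R$, each with at least two atoms, we want to find the limit of
\[
F_N=\frac1N\,\e\log\int\exp H_N(\sigma)\prod_{k\leq\kappa}d\mu_k^{\otimes N_k}(\sigma(k)).
\]

\noindent\textbf{Example.} Let $\kappa=2$ and $J=O_2^TDO_1$, where $D$ is a rectangular diagonal matrix. To a singular value $\varsigma$ of $D$ we attach one of the matrices
\[
\begin{pmatrix}0&\beta\varsigma\\ \beta\varsigma&0\end{pmatrix}
\quad\mbox{or}\quad
\begin{pmatrix}-b\varsigma^2&\varsigma\\ \varsigma&0\end{pmatrix}.
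\]
The remaining indices carry one species and the zero matrix. The first choice gives the bipartite model $\beta\sigma(2)\cdot J\sigma(1)$. With the second choice, integrating out $\sigma(2)$ gives the perceptron Hamiltonian $\sum_i g((J\sigma(1))_i)$ with
\begin{equation}\label{act}
g(h)=\log\int e^{\tau h}\,d\mu_2(\tau)-\frac{bh^2}{2}.
\end{equation}
The case $\kappa=1$ is the orthogonally invariant spin glass of \cite{MPR}.

\medskip
The formula for the limit has an entropy term and an energy term. A \emph{step path} is a function
\begin{equation}\label{path}
q=\sum_{j\leq r}a_j\mathbf 1_{[u_j,1]},\qquad 0<u_1<\ldots<u_r<1,\quad a_j\geq0 .
\end{equation}
Given a function $X_r$ on $\R^K$ and a standard Gaussian vector $z$, define recursively
\begin{equation}\label{rec}
X_{j-1}(w)=\frac1{u_j}\log\e\exp u_jX_j(w+\sqrt{a_j}\,z).
\end{equation}
Let $\nu$ be a finitely supported probability measure on $\R$ with second moment $d$. Using (\ref{rec}) with $K=1$ and $X_r(w)=\log\int e^{\tau w+\varphi(\tau)}d\nu(\tau)$, we set
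\begin{equation}\label{psiS}
\psi_\nu(q)=\inf_\varphi\Bigl(X_0(0)-\int\varphi\,d\nu\Bigr)-\frac{d\,q(1)}2,
\qquad
S_\nu(\pi)=\sup_q\Bigl(\psi_\nu(q)+\frac12\int_0^1q\pi\Bigr).
\end{equation}
The infimum is over functions on the support of $\nu$, and the supremum is over step paths. Next, for $c\in[0,\infty)^\kappa$, let
\begin{equation}\label{G}
G(c)=\min_{\theta\in\R^\kappa}\Bigl(\sum_k\alpha_k\theta_k-\sum_s\rho_s\log\det\bigl(I+\theta-\sqrt c\,M_s\sqrt c\bigr)\Bigr).
\end{equation}
Here and below, a vector in $\R^\kappa$ that appears next to $M_s$ stands for the corresponding diagonal matrix indexed by $I_s$. The minimum is over those $\theta$ for which all the matrices are positive definite. For a bounded function $f$ on $[0,1]$ that is constant near zero, we write
\[
\Tr f=f(0)+\int_0^1\frac{f(0)-f(u)}{u^2}\,du .
\]
Finally, consider measures $\nu=(\nu_k)$ with second moments $d_k$ and step paths $\pi=(\pi_k)$ with $\pi_k(1)<d_k$. We define
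\[
c_{\pi_k}(u)=d_k-u\pi_k(u)-\int_u^1\pi_k,\qquad
\GG(\pi)=\frac12\Tr G(c_{\pi_1},\ldots,c_{\pi_\kappa}),
\]
and
\[
\PP(\nu)=\inf_\pi\Bigl(\sum_k\alpha_kS_{\nu_k}(\pi_k)+\GG(\pi)\Bigr).
\]
We can now state the main result.

\begin{theorem}\label{Th1}
The free energy converges, and
\[
\lim_{N\to\infty}F_N=\sup_\nu\Bigl(\PP(\nu)-\sum_k\alpha_k\,\mathrm{KL}(\nu_k\,|\,\mu_k)\Bigr),
\]
where $\nu_k$ ranges over the probability measures with rational weights and the same support as $\mu_k$.
\end{theorem}

In \cite{PVec}, the free energy is first computed with the self-overlap constrained. We will constrain the whole empirical distribution of the spins, as is done for Gaussian models in \cite{CHI}. Let $F_N(\nu)$ be defined like $F_N$, but with $\mu_k^{\otimes N_k}$ replaced by the uniform measure on the vectors with a given empirical distribution. This distribution is assumed to be carried by the support of $\nu_k$ and to converge to $\nu_k$.

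\begin{theorem}\label{Th2}
If each $\nu_k$ has rational weights and at least two atoms, then $F_N(\nu)\to\PP(\nu)$.
\end{theorem}

The finiteness assumptions can be removed by approximation. Let $J=O_2^TDO_1$ be of size $n'\times n$, where $n'/n$ converges to a positive limit. Suppose that the empirical distribution of the singular values converges to a compactly supported measure, and that their largest distance to its support tends to zero.

\begin{corollary}\label{Cor}
For any compactly supported probability measures $\mu,\mu'$, any $\beta$ and any bounded continuous function $g$, the quantities
\[
\frac1n\e\log\!\int\! e^{\beta\tau\cdot J\sigma}d\mu^{\otimes n}(\sigma)\,d\mu'^{\otimes n'}(\tau),\qquad
\frac1n\e\log\!\int\! e^{\sum_ig((J\sigma)_i)}d\mu^{\otimes n}(\sigma),\qquad
\frac1n\e\|J\|_{\infty\to1}
\]
converge as $n\to\infty$. Their limits are obtained from the formula in Theorem \ref{Th1} by the approximations described in Section \ref{SecCor}.
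\end{corollary}

For instance, let $J=O$ be a Haar orthogonal matrix and let $\mu=\mu'=\nu$ be uniform on $\{-1,1\}$. Then $\varphi=0$ is optimal in (\ref{psiS}), so $\psi_\nu$ is given by the usual Parisi recursion started from $\log\cosh$. The first limit equals
\begin{equation}\label{Haar}
f(\beta)=\inf_{\pi_1,\pi_2}\Bigl(S_\nu(\pi_1)+S_\nu(\pi_2)+\frac12\Tr\Bigl(\Delta-1-\log\frac{1+\Delta}2\Bigr)\Bigr),
\quad \Delta=\sqrt{1+4\beta^2c_{\pi_1}c_{\pi_2}},
\end{equation}
and $n^{-1}\e\|O\|_{\infty\to1}\to\lim_{\beta\to\infty}f(\beta)/\beta$. Bounds on this norm were obtained in \cite{GLPV} in connection with Bell inequalities.

When $\kappa=1$, the function $G$ is the integral of the $R$-transform, familiar from \cite{MPR,GM}. When $\kappa=2$, it plays the role of the two-variable function in the replica symmetric formulas of \cite{Kab,ShK}. The orthogonally invariant Ising model was solved at high temperature in \cite{BS,FW} and recently at all temperatures, with external fields, in \cite{O1}. For bi-orthogonally invariant patterns, Kabashima's formula was proved for convex problems in \cite{GAK}, and the spherical perceptron was solved in \cite{O2}. In the two all-temperature results \cite{O1,O2}, only one side of the disorder sees a weight that is not rotation invariant. Theorem \ref{Th1} allows arbitrary weights on both sides. For Gaussian disorder, non-convex models are now well understood, see \cite{Mou,CM,CIM,BM,CHI}, and also \cite{CMp} for perceptrons. These works use a Hamilton--Jacobi equation that comes from adding the disorder in independent pieces. This is not possible for a Haar matrix, and for the same reason we have no Guerra interpolation.

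Our upper bound will instead replace the spins, block by block, with spherical spins in suitable cascade fields. After synchronization, the rest of the system acts on a block as a Gaussian cascade field. The replacement is then governed by an inequality between one-block functionals (Lemma \ref{LemKey}), and the final spherical model reduces to a determinant. The lower bound will follow the Aizenman--Sims--Starr scheme \cite{AS2}, as in \cite{PVec}. We will combine it with identities that come from the invariance of the Haar measure and that become algebraic once the overlaps are synchronized.

Several other ideas are borrowed. The use of cascade fields to prescribe the overlap, and the choice of perturbation parameters by maximization, come from Mourrat \cite{Mou}. The self-consistency argument in Lemma \ref{LemCrit} follows Chen and Mourrat \cite{CM}. Concavity of the one-site functional was proved for Ising spins, and used to turn a critical point into an optimizer, in \cite{CIM,BM}. We will prove the version needed here from H\"ormander's $L^2$ estimate. Let us also mention a limitation. Lemma \ref{LemKey} concerns scalar paths, so our proof does not cover several species rotated by the same matrix.

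In Section \ref{SecFun} we study the cascade functionals, in Section \ref{SecRed} we reduce the problem to systems made of blocks, and in Section \ref{SecPert} we introduce the perturbation. The upper bound is proved in Section \ref{SecUp}. Section \ref{SecConc} is devoted to concavity, and the lower bound occupies Sections \ref{SecCav1} and \ref{SecCav2}. Theorem \ref{Th1} and Corollary \ref{Cor} are deduced in Section \ref{SecCor}.

\section{Cascade functionals}\label{SecFun}

\noindent\textbf{Remark.} Rescaling the spins of a species and compensating in the matrices $M_s$ changes neither $F_N(\nu)$ nor $\PP(\nu)$. Until Section \ref{SecCor}, we therefore assume that all $d_k=1$. We write $L$ for constants that depend only on the model. Constants in $O(\cdot)$ may also depend on auxiliary parameters that stay fixed as $N\to\infty$.

\medskip
We first recall the algebra of Parisi matrices \cite{MP}. A \emph{pair} $A$ consists of a diagonal value $\bar A$ and a bounded function $A(u)$ on $[0,1]$. Let
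\[
\hat A(u)=\bar A-uA(u)-\int_u^1A .
\]
The product $A*B$ of scalar pairs has the diagonal value $\bar A\bar B-\int_0^1AB$, and
\begin{equation}\label{prod}
(A*B)(u)=\bar AB(u)+A(u)\bar B-\int_0^uAB-uA(u)B(u)-A(u)\int_u^1B-B(u)\int_u^1A .
\end{equation}
Comparing the values at $u=1$ and the increments, one sees that $\widehat{A*B}=\hat A\hat B$. If $A$ and $B$ vanish near zero, then
\begin{equation}\label{Trhat}
\Tr\hat A=\bar A,\qquad \Tr(\hat A\hat B)=\bar A\bar B-\int_0^1AB .
\end{equation}
A step function $f$ with jumps $\Delta f(u_j)$ equals $\hat A$ for a unique pair $A$ vanishing near zero. The jumps of $A$ are $-\Delta f(u_j)/u_j$, and
\begin{equation}\label{parts}
\Tr f=f(1)-\sum_j\Delta f(u_j)/u_j .
\end{equation}
We call a pair $P$ of symmetric matrices \emph{monotone} if $0\leq P(u)\leq P(u')\leq\bar P$ for $u\leq u'$. By (\ref{parts}), for a monotone step pair vanishing near zero and a smooth function $F$,
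\begin{equation}\label{C1}
|\Tr F(\hat P)|\leq L\|F\|_{C^1}(1+\tr\bar P),
\end{equation}
where the norm is taken over the matrices between $0$ and $\hat P(0)$.

\begin{lemma}\label{LemG}
The function $G$ is smooth on $[0,1]^\kappa$, and $\GG$ is Lipschitz in the $L^1$ norm.
\end{lemma}
\begin{proof}
The expression in (\ref{G}) is strictly convex in $\theta$. It tends to $+\infty$ at infinity and at the boundary of its domain. By the implicit function theorem, $G$ is an analytic function of $(\sqrt{c_k})\in\R^\kappa$. Conjugation by diagonal sign matrices shows that it is even in each of these variables, so it is smooth in $c$.

Write $\partial_kG(c_\pi)=\hat Q_k$ as above. The jumps of $Q_k$ are bounded by $L$ times the jumps of $\pi$, so $|Q_k(u)|\leq L$. By (\ref{Trhat}), the derivative of $\GG$ in a direction $\dot\pi$ equals $-\frac12\sum_k\int Q_k\dot\pi_k$.
\end{proof}

Let $P$ be a monotone step pair vanishing near zero. We denote by $\Psi(f;P)$ the value $X_0(0)$ in (\ref{rec}), where the Gaussian increments now have covariances $\Delta P(u_j)$ and
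\[
X_r(w)=\log\e\exp f\bigl(w+(\bar P-P(1))^{1/2}z\bigr).
\]
This functional is convex in $f$, and it is additive over independent groups of coordinates.

\begin{lemma}\label{LemQ}
Let $f(w)=\frac12w\cdot Aw$ and suppose that $\hat P(0)^{1/2}A\hat P(0)^{1/2}\leq(1-\eta)I$ for some $\eta>0$. Then
\[
\Psi(f;P)=-\frac12\Tr\log\det(I-A\hat P).
\]
Moreover, $\Psi(\min(f,T);P)\to\Psi(f;P)$ as $T\to\infty$, uniformly over such $P$ with bounded $\bar P$.
\end{lemma}
\begin{proof}
By induction, $X_j$ is a constant plus a quadratic form with the matrix $A(I-\hat P(u_j)A)^{-1}$. The initial constant is $-\frac12\log\det(I-A\hat P(1))$, and the step $j$ adds $(2u_j)^{-1}\Delta\log\det(I-A\hat P)(u_j)$. The formula follows from (\ref{parts}).

The derivative of $\Psi$ at $f$ is an expectation $\e_f$. By convexity,
\[
t\,\e_f|w|^2\leq\Psi(f+t|w|^2;P)-\Psi(f;P),
\]
and for small $t>0$ the right side is uniformly bounded by (\ref{C1}). Since $w$ is Gaussian under $\e_f$, the bound $\Psi(f;P)-\Psi(\min(f,T);P)\leq\e_f(f-T)_+$ gives the second claim.
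\end{proof}

For a probability measure on the sphere of radius $\sqrt K$ in $\R^K$, start (\ref{rec}) from its log-Laplace transform and consider
\begin{equation}\label{block}
\psi(q)=\frac1KX_0(0)-\frac{q(1)}2 .
\end{equation}
We will use the following standard facts about the Ruelle probability cascades, see \cite{Pbook}. Let $\zeta(t)=u_j$ for $q(u_j-)\leq t<q(u_j)$. Let $\Phi$ solve $\partial_t\Phi+\frac12(\Delta\Phi+\zeta|\nabla\Phi|^2)=0$ with $\Phi(q(1),\cdot)=X_r$, and let $dZ=\zeta\nabla\Phi\,dt+dB$ with $Z_0=0$. Put
\[
p(t)=\frac1K\e|\nabla\Phi(t,Z_t)|^2,\qquad p_q(u)=p(q(u)).
\]
Then $p_q(u)$ is the mean overlap $\tau^1\cdot\tau^2/K$ of two replicas, given that they split at the level $u$. The derivative of $\psi$ in a direction $\dot q$ is $-\frac12\int\dot q\,p_q$. In particular, $\psi$ is Lipschitz in $L^1$ and extends to all bounded non-decreasing paths $q\geq0$.

Suppose that the weights of $K\nu$ are integers, and let $\Omega_K\subseteq\R^K$ be the set of vectors with empirical distribution $\nu$. We write $\psi_K$ for the functional (\ref{block}) of the uniform measure on $\Omega_K$, and we define $S_K$ from $\psi_K$ as in (\ref{psiS}). Then
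\begin{equation}\label{Klim}
\psi_K\leq\psi_\nu+\frac{L\log K}K,\qquad\lim_{K\to\infty}\psi_K(q)=\psi_\nu(q),\qquad\lim_{K\to\infty}S_K(\pi)=S_\nu(\pi).
\end{equation}
The inequality holds because $\nu^{\otimes K}(\Omega_K)\geq K^{-L}$. The matching lower bound is the Lagrange multiplier lemma of \cite[Section 7]{PVec}, applied to the vector of indicators of the atoms. (That lemma constrains the empirical distribution up to $\eps$, and changing $\eps K$ coordinates has a vanishing effect as $\eps\downarrow0$.) The last statement follows from the first two.

\begin{lemma}\label{LemJump}
For the uniform measure on $\Omega_K$, we have $u_ja_j\leq\Delta(1/c_{p_q})(u_j)$ for all $j$.
\end{lemma}
\begin{proof}
Let $\chi_t=\nabla^2\Phi(t,Z_t)$ and $c(t)=\e\tr\chi_t/K>0$. By It\^o's formula, $p'=\e\tr\chi^2/K\geq c^2$ and $c'=-\zeta p'$. Therefore, $(1/c)'\geq\zeta$. Since $c=1-p$ at the time $q(1)$, integration by parts gives $c(q(u))=c_{p_q}(u)$.
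\end{proof}

By \cite[Proposition 3.1]{Tal}, the functional (\ref{block}) of the uniform measure on the whole sphere converges as $K\to\infty$ to
\begin{equation}\label{psisp}
\psi_\sph(q)=\min_b\frac12\bigl(b-1-\Tr\log\ell\bigr),\qquad \ell(u)=b+uq(u)+\int_u^1q,
\end{equation}
where the minimum is over $b$ such that $\ell(0)>0$. Let $S_\sph(\pi)=\frac12\Tr\log c_\pi$. By (\ref{Trhat}),
\begin{equation}\label{lc}
\Tr(\ell c_\pi)=b+\int q\pi .
\end{equation}
If we choose $b$ so that $\ell(0)c_\pi(0)=1$, then the function $\ell c_\pi-1-\log(\ell c_\pi)$ is non-negative and vanishes near zero. Its trace is non-positive, which gives
\begin{equation}\label{spineq}
\psi_\sph(q)\leq S_\sph(\pi)-\frac12\int q\pi .
\end{equation}
The minimizer in (\ref{psisp}) is unique and satisfies $\Tr(1/\ell)=1$. Hence $1/\ell=c_\pi$ for a step path $\pi$ with $\pi(1)<1$. For this path (\ref{spineq}) is an equality, and the derivative of $\psi_\sph$ in a direction $\dot q$ is $-\frac12\int\dot q\pi$.

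The next lemma is the basis of the upper bound.

\begin{lemma}\label{LemKey}
Fix a grid $(u_j)$, a path $\pi^*$ on this grid with $\pi^*(1)<1$, and $B>0$. There exists $B'$, independent of $K$, with the following property. For any path $q_0\leq B$ on the grid, there is a path $q\leq B'$ on the grid such that
\[
\psi_K(q_0)-S_K(\pi^*)\leq\psi_\sph(q_0+q)+\frac12\int q\pi^*-S_\sph(\pi^*).
\]
\end{lemma}
\begin{proof}
All paths in the proof are of the form (\ref{path}) with the given grid. Applying (\ref{spineq}) to the path equal to $(1+\pi^*)/2$ on $[u_1,1]$, we see that $\psi_\sph(q_0+q)+\frac12\int q\pi^*$ tends to $-\infty$ as $q(1)\to\infty$, uniformly in $q_0$. Let $q$ maximize this function, and let $\pi$ be the path that gives equality in (\ref{spineq}) for $q_0+q$. The first order conditions state that
\begin{equation}\label{tails}
\int_{u_j}^1(\pi-\pi^*)\geq0\ \mbox{ for all } j,\qquad\int q(\pi-\pi^*)=0 .
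\end{equation}
The maximum therefore equals $S_\sph(\pi)-\frac12\int q_0\pi$. Let $S\leq S_K$ be defined like $S_K$, with the supremum restricted to the grid. Since $\psi_K(q_0)\leq S(\pi)-\frac12\int q_0\pi$, it is enough to show that
\begin{equation}\label{mono}
S(\pi)-S(\pi^*)\leq S_\sph(\pi)-S_\sph(\pi^*).
\end{equation}

Let $\pi_t=\pi^*+t(\pi-\pi^*)$. By (\ref{Trhat}),
\[
\frac d{dt}S_\sph(\pi_t)=\frac12\sum_j\frac{\Delta(1/c_{\pi_t})(u_j)}{u_j}\int_{u_j}^1(\pi-\pi^*).
\]
Minkowski's inequality in the recursion gives $\psi_K(q')\leq-\frac12\int q'+\log|\Omega_K|/(Ku_1)$, so the supremum defining $S(\pi_t)$ is attained at some $q'$ with jumps $a_j'$. Then $\frac12\sum_ja_j'\int_{u_j}^1(\pi-\pi^*)$ is a subgradient of the convex function $t\mapsto S(\pi_t)$. In view of (\ref{tails}), the inequality (\ref{mono}) will follow from
\begin{equation}\label{jumps}
u_ja_j'\leq\Delta(1/c_{\pi_t})(u_j).
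\end{equation}
This is clear if $a_j'=0$, so suppose that $a_j'>0$. By optimality of $q'$, the function $\int_u^1(p_{q'}-\pi_t)$ is non-negative on the grid and vanishes at $u_j$. Hence $p_{q'}\leq\pi_t$ immediately to the right of $u_j$, and $p_{q'}\geq\pi_t$ immediately to the left. (For $j=1$, the latter holds because $\pi_t=0$ there.) Consequently,
\[
c_{p_{q'}}(u_j)\geq c_{\pi_t}(u_j),\qquad c_{p_{q'}}(u_j-)\leq c_{\pi_t}(u_j-),
\]
and (\ref{jumps}) follows from Lemma \ref{LemJump}.
\end{proof}

\section{Reduction to blocks}\label{SecRed}

We start with three elementary observations, in which the spins may also take the value zero. The first one is that
\begin{equation}\label{Lip}
|H_N(\sigma)-H_N(\sigma')|\leq L\sqrt N\,|\sigma-\sigma'| .
\end{equation}
Therefore, if each of two sets of configurations lies within Hamming distance $\eta N$ of the other, their free energies differ by an amount that vanishes with $\eta$.

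Second, $H_N(\sigma)$ is $LN$-Lipschitz in $O_k$. Multiplying $O_k$ on the right by a coordinate reflection changes it by at most $L\sqrt N$, and does not change it if that coordinate of $\sigma(k)$ is zero. By concentration on the special orthogonal group \cite[Theorem 5.17]{Mec}, the logarithm of the partition function is subgaussian on the scale $\sqrt N$.

Third, one can add an index to the system as follows. For a species $k$, let $e$ be the new basis vector, let $\omega=(\omega',\omega_0)$ be uniform on the unit sphere of $\R^{N_k+1}$, and let $R$ be the reflection that exchanges $\omega$ and $e$. Then $O_k^+=(O_k\oplus1)R$ is a Haar matrix, and
\[
O_k^+(\sigma(k),0)=(x(k)-a_kv_k,\,a_k),\qquad a_k=\omega'\cdot\sigma(k),\quad v_k=\frac{O_k\omega'}{1-\omega_0}.
\]
Let $M$ be the direct sum of the matrices $M_{s(i)}$, let $M_{kk'}$ be its blocks between species, and put
\[
y=Mx,\qquad b_k=v_k\cdot y(k).
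\]
If the new index has label $s$ and the new spins are zero, the Hamiltonian changes by
\begin{equation}\label{add}
\frac12a\cdot M_sa-a\cdot b+\frac12\sum_{k,k'\in I_s}a_ka_{k'}\,v_k\cdot M_{kk'}v_{k'} .
\end{equation}
By Jensen's inequality, the expected log-partition function decreases by at most $L$.

The system can be placed between a slightly smaller and a slightly larger one whose proportions of labels are exactly equal to given rational numbers close to $\rho_s$. The quantity $\PP(\nu)$ is continuous in $(\rho_s)$, by (\ref{C1}) and because $S_\nu\geq S_\nu(0)=0$. By the first and third observations, we may therefore assume that the $\rho_s$ are rational, that there are exactly $N\rho_s$ indices with label $s$, and that $N$ is a multiple of any given integer $N_0$.

Fix a small rational $\delta>0$ and an integer $K$ such that all $K\nu_k$ have integer weights. We add the index $k$ to $\Omega_K,\psi_K,S_K$ when they refer to $\nu_k$. In the \emph{block system}, $\delta N_k$ coordinates of the species $k$ are \emph{empty}, which means that their spins are zero. The other coordinates form blocks of size $K$, which are independent and uniform on $\Omega_{K,k}$. We take $N_0$ such that $N_0\rho_s$, $\delta\alpha_kN_0/K$ and $(1-\delta)\alpha_kN_0/K$ are integers, and we denote the free energy by $F_N^{\delta,K}$.

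\begin{lemma}\label{LemBlock}
$\lim_{\delta\downarrow0}\limsup_{K\to\infty}\limsup_{N\to\infty}|F_N(\nu)-F_N^{\delta,K}|=0$.
\end{lemma}
\begin{proof}
By the first observation, we can replace $F_N(\nu)$ by the free energy of the set $T$ of configurations that vanish on the empty coordinates and have empirical distributions $\nu_k$ elsewhere. The block configurations make up a proportion at least $e^{-\eta N}$ of $T$, where $\eta=L\log K/K$. Using random permutations, we can cover $T$ by $LNe^{\eta N}$ permuted copies of this subset. Their partition functions have the same distribution. By concentration, the two free energies differ by at most $L\sqrt\eta+o(1)$.
\end{proof}

\section{Perturbation and synchronization}\label{SecPert}

Suppose that each configuration determines finitely many vectors of bounded norm in a Hilbert space. These vectors may depend on the matrices $O_k$. Let $R_{\ell,\ell'}$ be the matrix of scalar products between the vectors of two replicas. As in \cite[Section 5]{PVec}, consider the countable family of independent Gaussian fields with covariances
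\[
\prod_{j\leq m}\bigl(R_{1,2}^{\circ p}\lambda^j,\lambda^j\bigr)^{n_j},
\]
where $p,m,n_j\geq1$ are integers, the vectors $\lambda^j$ are rational, and $\circ$ denotes the entrywise power. These fields are Gaussian polynomials in the vectors. We multiply each of them by a positive constant so that its covariance is bounded by one and is $1$-Lipschitz in $R_{1,2}$. We also require that, in dimension $N$, the expected supremum of its gradient be at most $\sqrt N$.

Let $t_N=N^{1/3}$. Let $(T_j)_{j\geq1}$ list these fields multiplied by $t_N$, together with the entries of $R_{1,1}$ normalized to lie in $[-1,1]$ and multiplied by $t_N^2$. For $\gamma\in[1,2]^{\mathbb N}$, we add $\sum_j2^{-j}\gamma_jT_j$ to the Hamiltonian and denote the partition function by $Z(\gamma)$. The \emph{optimized free energy} is
\begin{equation}\label{opt}
\max_\gamma\Bigl(\e\log Z(\gamma)-20\,t_N^2\sum_j2^{-j}(\gamma_j-3/2)^2\Bigr).
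\end{equation}
It differs from the unperturbed $\e\log Z$ by $O(t_N^2)$. In all systems below,
\begin{equation}\label{fluct}
\sup_\gamma\e|\log Z(\gamma)-\e\log Z(\gamma)|=O(\sqrt N).
\end{equation}
Indeed, this is standard conditionally on the matrices $O_k$. By Gaussian interpolation, the conditional expectation is $O(N)$-Lipschitz in $O_k$, and we can argue as in Section \ref{SecRed}.

Let $(u_{\ell,\ell'})$ be the overlap array of the Ruelle probability cascades with $u_{1,2}$ uniform on $[0,1]$.

\begin{lemma}\label{LemSync}
Suppose that $\gamma=\gamma^N$ achieves the maximum in (\ref{opt}) up to $O(\sqrt N)$. Then every subsequential limit of the array $(R_{\ell,\ell'})$ under $\e\la\cdot\ra$ has the form
\[
R_{\ell,\ell}=\bar P,\qquad R_{\ell,\ell'}=P(u_{\ell,\ell'})\ \mbox{ for }\ell\neq\ell',
\]
for a non-random monotone pair $P$.
\end{lemma}
\begin{proof}
The derivative of $\e\log Z$ in $\gamma_j$ is at most $4\cdot2^{-j}t_N^2$ in absolute value, so $\gamma_j\in[5/4,7/4]$ for large $N$. Let $m$ be the derivative of the penalty in $\gamma_j$, let $X=2^{-j}T_j-m$, and let $Y_\pm=\log\la e^{\pm\eps X}\ra$. Near-optimality and (\ref{fluct}) give $\e(Y_\pm)_+\leq20\eps^2t_N^2+O(\sqrt N)$. Since $\eps\la|X|\ra\leq\log(e^{Y_+}+e^{Y_-})$ and $\eps$ is arbitrary, we get $\e\la|X|\ra=o(t_N^2)$.

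Thus $R_{1,1}$ concentrates, and Gaussian integration by parts shows that the limit satisfies the matrix Ghirlanda--Guerra identities of \cite[Theorem 3]{PVec}. By the synchronization theorem \cite[Theorem 4]{PVec}, $R_{\ell,\ell'}$ is then a Lipschitz function of its trace, with values in the positive semidefinite matrices and non-decreasing in their order. The array of traces satisfies the classical Ghirlanda--Guerra identities, so it is generated by the Ruelle probability cascades \cite{PUltra,Pbook}.
\end{proof}

We will use this together with the continuity of cavity functionals in the overlap array \cite[Theorems 1.3 and 1.4]{Pbook}. Let $w(\sigma)$ be a field that, conditionally on the Gibbs measure, is uniformly subgaussian and asymptotically centred Gaussian. Suppose that its covariance is a linear function of the overlaps, described in the limit by a monotone pair $Q$. If $f$ is continuous and $-O(1+|w|^2)\leq f\leq O(1+|w|)$, then
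\begin{equation}\label{cav}
\e\log\la\exp f(w)\ra\to\Psi(f;Q).
\end{equation}
The right side is the limit of $\Psi(f;Q^n)$ over step pairs $Q^n$ that converge to $Q$ in $L^1$. The same convergence holds for bounded observables under the reweighted measure.

Our main example is the following. Let $E_k$ be the projection onto the span of the columns of $O_k$ that correspond to empty coordinates. Suppose that we fill $K$ of these coordinates with a block $\tau$, and let $V$ be the matrix of the corresponding columns. The Hamiltonian changes by
\begin{equation}\label{fill}
\tau\cdot V^Ty(k)+\frac12\tau\cdot V^TM_{kk}V\tau .
\end{equation}
Given $E_k$ and the columns that are in use, $V$ is a uniform frame in the range of $E_k$. Hence $V^Ty(k)$ is a field of the above type, with the covariance
\begin{equation}\label{U}
\frac{y^1(k)\cdot E_ky^2(k)}{\delta N_k}\,I .
\end{equation}
Also, uniformly over $|\tau|^2=K$, the second term in (\ref{fill}) converges in $L^1$ to $Km_k/2$, where
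\[
m_k=\frac1{\alpha_k}\sum_{s:\,k\in I_s}\rho_s(M_s)_{kk}.
\]
If the pair $U_k$ describes the limit of (\ref{U}), then filling the block changes $\e\log Z$ by
\begin{equation}\label{incr}
K\Bigl(\psi(U_k)+\frac12(\bar U_k+m_k)\Bigr)+o(1),
\end{equation}
provided that the perturbation is left unchanged. Here $\psi$ is the functional (\ref{block}) of the law of $\tau$.

\section{Upper bound via spherical replacement}\label{SecUp}

Fix step paths $\pi^*=(\pi^*_k)$ with $\pi_k^*(1)<1$, and fix $\delta,\eps>0$. The covariance (\ref{U}) is bounded by $B=L/\delta$. Choose a grid $(u_j)_{j\leq r}$ that contains the jumps of $\pi^*$ and has mesh at most $\eps/B$, and take $B'$ from Lemma \ref{LemKey}. Take $K$ so large that the functional (\ref{block}) of the sphere is within $\eps$ of $\psi_\sph$ on all paths on the grid that are bounded by $B+B'$.

We enlarge the configuration by a leaf $\alpha\in\mathbb N^r$ of the Ruelle probability cascades with parameters $(u_j)$. A \emph{spherical block with path $q$} is uniformly distributed on the sphere $|\tau|^2=K$, and it comes with the additional Hamiltonian
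\[
\tau\cdot w(\alpha)-Kq(1)/2 .
\]
Here $w$ is a new cascade field with covariance $q(u_{\alpha\wedge\alpha'})I$, where $u_0=0$.

\begin{lemma}\label{LemRepl}
One can replace each block $i$ of the block system, of species $k(i)$, by a spherical block with a non-random path $q_i\leq B'$ on the grid, in such a way that the new partition function $Z'$ satisfies
\[
NF_N^{\delta,K}\leq\e\log Z'+K\sum_i\Bigl(\frac12\int q_i\pi^*_{k(i)}+(S_{K,k(i)}-S_\sph)(\pi^*_{k(i)})\Bigr)+L\eps N+o(N).
\]
\end{lemma}
\begin{proof}
Divide the blocks into $O(N^{1/6})$ groups of at most $N^{5/6}$ blocks. Each group will be treated with its own perturbation. Adding and removing these perturbations costs $O(N^{1/6}t_N^2)=o(N)$ in total.

Fix a group. Let $y^\circ$ be the vector $y$ computed with the spins of the group set to zero. Let $E_k^\circ$ be the projection onto the span of the columns of $O_k$ that are empty or belong to the group. We build the perturbation from the vectors $E_k^\circ y^\circ(k)/\sqrt N$ and from one more vector, orthogonal to them, whose scalar products are $(\alpha\wedge\alpha')/r$. The perturbation does not depend on the spins of the group. Like the fields $w$, it is a cascade field in $\alpha$, so it does not change the law of $\alpha^1\wedge\alpha^2$.

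Suppose that some blocks have been replaced, and consider the next block of the group, of species $k$. Let $\gamma$ maximize (\ref{opt}) for the current system. Emptying the block changes $\e\log Z(\gamma)$ by $O(1)$ uniformly in $\gamma$, by (\ref{fill}) and Jensen's inequality. Therefore, Lemma \ref{LemSync} applies to the system in which this block is empty.

In that system, $|E_ky(k)-E_k^\circ y^\circ(k)|=o(\sqrt N)$ in Gibbs probability. Indeed, $|y-y^\circ|=o(\sqrt N)$ for all configurations. If the whole group were empty, $E_k^\circ-E_k$ would be a uniform projection of rank $o(N)$ inside the range of $E_k^\circ$, conditionally on the Gibbs measure. For any $\eta>0$, the event $|(E_k^\circ-E_k)y^\circ(k)|^2\geq\eta N$ would then have exponentially small weight. With high probability, restoring the other blocks of the group increases this weight by a factor of at most $e^{o(N)}$.

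Along any sequence of such steps, we can thus pass to a subsequence on which (\ref{U}) converges to a monotone pair $U$, synchronized with $\alpha^1\wedge\alpha^2$. By (\ref{incr}), restoring the original block adds
\[
K\bigl(\psi_{K,k}(U)+(\bar U+m_k)/2\bigr)+o(1).
\]
Inserting instead a spherical block with path $q$ gives the same expression, with $\psi_{K,k}(U)$ replaced by the functional of the sphere at $U+q$. Approximate $U$ within $\eps$ in $L^1$ by a path $q_0$ on the grid, and take $q$ from Lemma \ref{LemKey}. For large $N$, the optimized free energy before the replacement then exceeds the one after it by at most
\[
K\Bigl(\frac12\int q\pi_k^*+(S_{K,k}-S_\sph)(\pi_k^*)+L\eps\Bigr).
\]
Since the sequence of steps was arbitrary, such a path $q$ exists at every step once $N$ is large. Summing over the blocks finishes the proof.
\end{proof}

We now fill the empty coordinates with spherical blocks with $q_i=0$, and denote the partition function by $Z''$. By (\ref{Lip}), this changes the logarithm by at most $L\sqrt\delta N$.

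\begin{lemma}\label{LemGauss}
There exist $\eta_K\to0$ such that, for any non-random paths $q_i\leq B'$ on the grid,
\[
\e\log Z''+\frac K2\sum_i\int q_i\pi^*_{k(i)}\leq N\Bigl(\sum_k\alpha_kS_\sph(\pi_k^*)+\GG(\pi^*)+\eta_K\Bigr).
\]
\end{lemma}
\begin{proof}
Let $c(u)=(c_{\pi_k^*}(u))_k$. Let $\theta(u)$ be the corresponding minimizer in (\ref{G}), and put $\lambda_k=(1+\theta_k)/c_k$. Then $\lambda-M_s>0$ and
\begin{align}
\alpha_kc_k&=\sum_{s:\,k\in I_s}\rho_s\bigl((\lambda-M_s)^{-1}\bigr)_{kk},\label{stat}\\
G(c)&=\sum_k\alpha_k(\lambda_kc_k-1-\log c_k)-\sum_s\rho_s\log\det(\lambda-M_s).\label{Glam}
\end{align}
For each block, define $\ell_i$ from $b_i$ and $q_i$ as in (\ref{psisp}), choosing $b_i$ so that $\ell_i(0)=\lambda_{k(i)}(0)$. We regard $\ell(u)$, $\lambda(u)$ and $c(u)$ as diagonal matrices of size $n=\sum_kN_k$, and we write $H_N=\frac12\sigma\cdot\mathcal M\sigma$.

On the sphere, $-Kq_i(1)=Kb_i-\ell_i(1)|\tau_i|^2$. The whole Hamiltonian is therefore
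\[
\frac K2\sum_ib_i-\frac12\sigma\cdot(\ell(1)-\mathcal M)\sigma+\sigma\cdot w(\alpha).
\]
Multiply each block by an independent factor, uniform on $[1-K^{-1},1+K^{-1}]$. On average, this changes the Hamiltonian by $O(N/K^2)$, with a constant that does not depend on $K$. By Stirling's formula, the rescaled block has a Lebesgue density bounded by $(2\pi e)^{-K/2}e^{o(K)}$. Jensen's inequality thus bounds $Z''$ by a Gaussian integral over $\R^n$. Since $\ell(u)\geq\lambda(0)>\mathcal M$, we can compute this integral and apply Lemma \ref{LemQ} with $A=(\ell(1)-\mathcal M)^{-1}$ and $\hat P=\ell(1)-\ell$. Together with (\ref{lc}), this bounds the left side in the lemma by
\begin{equation}\label{det}
\frac12\Tr\Bigl(\tr(\ell c)-\e\log\det(\ell-\mathcal M)\Bigr)-\frac n2+N\eta_K .
\end{equation}
By concavity of $\log\det$,
\[
\log\det(\ell-\mathcal M)\leq\log\det(\lambda-\mathcal M)+\tr\bigl((\lambda-\mathcal M)^{-1}(\ell-\lambda)\bigr).
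\]
Rotation invariance and (\ref{stat}) give $\e(\lambda-\mathcal M)^{-1}=c$. Hence the function under $\Tr$ in (\ref{det}) is at least $\tr(\lambda c)-\log\det(\lambda-\mathcal M)$, with equality near $u=0$. A non-negative function that vanishes near zero has non-positive $\Tr$, so we can replace $\ell$ by $\lambda$ in (\ref{det}). It remains to use (\ref{Glam}).
\end{proof}

We combine the last two lemmas and let $N\to\infty$, then $K\to\infty$, and then $\eps,\delta\downarrow0$. By (\ref{Klim}) and Lemma \ref{LemBlock}, and since $\pi^*$ is arbitrary,
\begin{equation}\label{upper}
\limsup_{N\to\infty}F_N(\nu)\leq\PP(\nu).
\end{equation}

\section{Concavity of the block functional}\label{SecConc}

The cavity computation will produce $\psi_K$, while the formula involves its Legendre transform. To connect the two, we need the following.

\begin{lemma}\label{LemConc}
The functional $\psi_K$ is concave. In particular, for any step paths $q$ and $q'$,
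\[
\psi_K(q')\leq\psi_K(q)-\frac12\int(q'-q)\,p_q .
\]
\end{lemma}

We will deduce this from a statement about optimal transport. Let $X_a\in\R^n$ be a vector with independent coordinates. Some of them are centred Gaussian with variances $a_i>0$, and the others have the standard Gumbel distribution. For a finitely supported law $\varrho$, let $\mathcal T(a)$ be the supremum of $\e X_a\cdot Y$ over all couplings with $Y\sim\varrho$.

\begin{lemma}\label{LemOT}
The function $\mathcal T$ is concave.
\end{lemma}
\begin{proof}
Since $\mathcal T$ is continuous in both laws in the quadratic Wasserstein distance, we may convolve $\varrho$ with a small Gaussian and tilt the Gumbel densities by $e^{-\eta x^2}$. Fix $a$, and write the density of $X=X_a$ as $e^{-V}$, where $V$ is uniformly convex. Let $\nabla\phi$ be the Brenier map from $e^{-V}$ to $\varrho$. Both densities are smooth and positive, so $\phi$ is smooth \cite{CF}. The Hessian of $-\log\varrho$ is bounded above, so the inverse map is Lipschitz by Caffarelli's contraction theorem \cite{Caf,CP}. Thus $H=\nabla^2\phi$ is uniformly positive definite. Since $\nabla\phi(X)$ has all moments, integration by parts shows that $|X|^p\tr H$ is integrable for every $p\geq 0$.

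Let $B$ be a diagonal matrix that vanishes on the Gumbel coordinates, and let $X^\eps=(I+2\eps B)^{1/2}X$. For a smooth compactly supported function $v$, Young's inequality gives
\[
\mathcal T(a+2\eps Ba)\leq\e(\phi+\eps v)(X^\eps)+\int(\phi+\eps v)^*\,d\varrho,
\]
with equality at $\eps=0$. Let $\xi(x)=HBx$ and $\|w\|^2=\e\,w\cdot H^{-1}w$. The second derivative of the right side at zero equals
\begin{equation}\label{second}
\e\bigl(BX\cdot HBX-B^2X\cdot\nabla\phi+2BX\cdot\nabla v\bigr)+\|\nabla v\|^2
=\|\xi+\nabla v\|^2-\e\tr(B^2aH),
\end{equation}
by Gaussian integration by parts. It is enough to show that the infimum of (\ref{second}) over $v$ is not positive. The upper symmetric second derivative of $\mathcal T$ is then non-positive along every line.

We use H\"ormander's estimate in the form of Demailly \cite[Th\'eor\`eme 4.1]{Dem}. We apply it to $(n,2)$-forms on the Stein manifold $\mathbb C^n/2\pi i\mathbb Z^n$, with the K\"ahler potential $\phi(\mathrm{Re}\,z)$ and the weight $V(\mathrm{Re}\,z)$. After averaging over the imaginary directions, it states that a closed square-integrable $2$-form $f$ on $\R^n$ can be written as $f=dw$ with
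\[
\|w\|^2\leq\e\sum_{i<j}\frac{f_{ij}^2}{\vartheta_i+\vartheta_j}.
\]
Here the components are taken, at each point, in an $H$-orthonormal frame in which $\nabla^2V$ is diagonal with entries $\vartheta_i$.

Take $f=d\xi$. The third derivatives of $\phi$ cancel, so the matrix of $f$ is $A-A^T$ up to sign, where $A=HB$. This form is square-integrable because $\e\tr H<\infty$. Since
\[
\frac{(A_{ij}-A_{ji})^2}{\vartheta_i+\vartheta_j}\leq\frac{A_{ij}^2}{\vartheta_j}+\frac{A_{ji}^2}{\vartheta_i},
\]
we obtain
\[
\|w\|^2\leq\e\tr\bigl(H^{-1}A(\nabla^2V)^{-1}A^T\bigr)=\e\tr(B^2aH).
\]
The form $w-\xi$ is closed, so it equals $\nabla v$ for some $v$ with $\|\nabla v\|<\infty$. As $H^{-1}$ is bounded, we can truncate, cut off and mollify $v$ to approximate it in this seminorm by smooth compactly supported functions. This finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemConc}]
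Fix a grid, and consider a finite tree of depth $r$ in which a vertex of depth $j-1$ has $n_j$ children. Each vertex of depth $j$ carries a Gaussian vector $\sqrt{a_j}\,z\in\R^K$ and a Gumbel variable divided by $u_j$. Each pair formed by a leaf and a point $\tau\in\Omega_K$ carries one more Gumbel variable. The score of such a pair is the sum of its own variable, the weighted Gumbel variables along the path to the leaf, and the products $\sqrt{a_j}\,z\cdot\tau$ along this path.

The scores are linear forms in a vector of the type $X_a$. Automorphisms of the tree and permutations of the $K$ coordinates preserve the law of this vector and act transitively on the pairs. Therefore, the pair with the largest score is uniformly distributed for every $a$. It follows that the expected maximal score equals $\mathcal T(a)$, where $\varrho$ is uniform on the coefficient vectors of the scores. It is concave in $(a_j)$ by Lemma \ref{LemOT}.

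For independent Gumbel variables $\Gamma_i$, we have
\[
\max_i(F_i+\Gamma_i/u)=u^{-1}\log\sum_ie^{uF_i}+\Gamma/u,
\]
where $\Gamma$ is again Gumbel and is independent of $(F_i)$. Also, $\e e^{t\Gamma}<\infty$ for $t<1$. Let $n_r\to\infty$, then $n_{r-1}\to\infty$, and so on. By the law of large numbers, the expected maximum converges to $X_0(0)$ after subtracting constants that do not depend on $a$. Hence $\psi_K$ is concave.
\end{proof}

\section{Cavity computation, part 1: identities}\label{SecCav1}

We return to the block system, with $\delta$ and $K$ fixed. Let $\Pi_s$ be the projection onto the indices with label $s$. We now build the perturbation from the vectors
\begin{equation}\label{vectors}
\Pi_sx(k)/\sqrt N,\qquad E_ky(k)/\sqrt N,
\end{equation}
viewed as elements of $\R^N$, and we let $\gamma^N$ maximize (\ref{opt}). Consider a subsequence along which the overlap array converges. By Lemma \ref{LemSync}, the matrices
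\[
\frac1{N\rho_s}\sum_{i:\,s(i)=s}x_i^1(x_i^2)^T
\]
are described in the limit by monotone pairs $P_s$, and (\ref{U}) is described by a monotone pair $U_k$. The products $x^1(k)\cdot x^2(k)$, $x^1(k)\cdot y^2(k)$ and $y^1(k)\cdot y^2(k)$, divided by $N_k$, are then described by
\begin{equation}\label{CWY}
(C_k,W_k,Y_k)=\frac1{\alpha_k}\sum_{s:\,k\in I_s}\rho_s\,\bigl(P_s,\ M_sP_s,\ M_sP_sM_s\bigr)_{kk}.
\end{equation}
We have $\bar C_k=1-\delta$, and we define the paths $\pi_k(u)=C_k(u)/(1-\delta)$.

\begin{lemma}\label{LemWard}
For all $s$ and $k,k'\in I_s$,
\begin{align}
(P_s)_{kk'}+W_k*(P_s)_{kk'}-C_k*(M_sP_s)_{kk'}&=\mathbf 1_{k=k'}\,C_k,\label{W1}\\
W_k&=m_kC_k+C_k*U_k.\label{W2}
\end{align}
\end{lemma}
\begin{proof}
Fix $k$, and write $x,y,E$ for $x(k),y(k),E_k$. Let $D_{ij}$ be the derivative along $O_k\to e^{tA}O_k$, where $A=e_ie_j^T-e_je_i^T$. Then
\[
D_{ij}x=Ax,\qquad D_{ij}E=AE-EA,\qquad D_{ij}H_N=y_ix_j-y_jx_i .
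\]
Let $z$ be one of the vectors $\Pi_sx^2(k')$ or $Ey^2$, and let $\varphi$ be a smooth function of $R_{1,2}$. By invariance of the Haar measure,
\[
\sum_{i,j}\e D_{ij}\la x_i^1z_j\varphi\ra=0 .
\]
The operator $\sum_{i,j}x_i^1z_jD_{ij}$ differentiates along a generator of norm $O(N)$. When it falls on $\varphi$ it contributes $O(N)$, and when it falls on the perturbation it contributes $O(t_NN^{3/2})$. Both are $o(N^2)$. Hence
\begin{equation}\label{ibp}
\e\Bigl\la\varphi\Bigl(N_k\,x^1\cdot z+\sum_{i,j}x_i^1D_{ij}z_j+\Lambda_1+\Lambda_2-2\Lambda_3\Bigr)\Bigr\ra=o(N^2),
\end{equation}
where $\Lambda_\ell=(x^1\cdot y^\ell)(x^\ell\cdot z)-(x^1\cdot x^\ell)(y^\ell\cdot z)$.

In the Ruelle probability cascades, the terms subtracted in (\ref{prod}) add up to
\[
2\,\e\bigl(A(u_{1,3})B(u_{2,3})\mid u_{1,2}=u\bigr).
\]
Therefore, $\Lambda_1+\Lambda_2-2\Lambda_3$ turns into a difference of two $*$-products in the limit. Up to $O(N)$, and using $Ex=0$, the sum $\sum_{i,j}x_i^1D_{ij}z_j$ equals
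\[
-\mathbf 1_{k=k'}N\rho_s\,x^1\cdot x^2
\qquad\mbox{or}\qquad
\tr(E)\,x^1\cdot y^2-\tr(EM_{kk})\,x^1\cdot x^2
\]
in the two cases. Also, $\tr E=\delta N_k$ and $\tr(EM_{kk})/N_k\to\delta m_k$. Thus (\ref{ibp}) gives (\ref{W1}) and (\ref{W2}) integrated against any function of the limiting overlap path. Both sides are constant on the intervals where this path is constant, so the identities hold for almost all $u$. The diagonal values are obtained in the same way, with $z$ depending on the first replica and with $\Lambda_1-\Lambda_2$ in (\ref{ibp}).
\end{proof}

When we fill a block or add an index, the vectors (\ref{vectors}) change, and so does the perturbation. Let us explain why this can be ignored. A bounded number of such operations involves a bounded number of random directions, namely the columns of $V$ in (\ref{fill}) and the vectors $v_k$ in (\ref{add}). Up to the normalization, the change in an overlap is $N^{-1}$ times a polynomial in the scalar products of these directions with finitely many vectors $Bx$. Here $B$ is a product of the matrices $\Pi_s$, $M_{kk'}$ and $E_k$, and the coefficients are bounded outside an event of exponentially small probability.

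Call a configuration \emph{regular} if all these scalar products are at most $\log N$ in absolute value. The directions are conditionally uniform given the original Gibbs measure, so the expected weight of the irregular configurations under this measure is smaller than any power of $N$. On regular configurations, the covariance and the deterministic part of the perturbation change by at most
\begin{equation}\label{small}
t_N^2N^{-1}(\log N)^{O(1)}=o(1).
\end{equation}
By Gaussian interpolation, the old and the new perturbations are therefore interchangeable on the regular set, both in the free energy and in Gibbs averages of bounded functions.

\begin{lemma}\label{LemCrit}
For each $k$, we have $\pi_k(1)<1$ and
\[
\psi_{K,k}(U_k)+\frac12\int U_k\pi_k\geq S_{K,k}(\pi_k).
\]
\end{lemma}
\begin{proof}
We take all limiting paths to be continuous at $u=1$. Fill one more block $\tau$ of species $k$, and give the new system its own perturbation with the same $\gamma^N$. In the new system, the blocks of species $k$ are exchangeable, and permuting them does not affect the vectors (\ref{vectors}).

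Denote the objects of the new system by a plus sign. Since $x(k)=x^+(k)-V\tau$ and $E_k=E_k^++VV^T$, the products $V^TBx$ are controlled by finitely many products $V^TB^+x^+$. The latter are the coordinates, in the new block, of vectors of norm $O(\sqrt N)$. By exchangeability, they have bounded second moments. Hence the regular set has probability $1-o(1)$ in the new system as well. By (\ref{small}), the new Gibbs measure is asymptotically the old one reweighted by (\ref{fill}).

For a continuous function $\varphi$, exchangeability gives
\[
\e\Bigl\la\varphi(R_{1,2})\frac{\tau^1\cdot\tau^2}K\Bigr\ra^+
=\e\Bigl\la\varphi(R_{1,2})\frac{\sigma^1(k)\cdot\sigma^2(k)}{(1-\delta)N_k+K}\Bigr\ra^+ .
\]
Reweighting the cascades by a cascade field preserves the law of the overlaps. If $P$ is the full limiting path, the right side therefore converges to $\int\varphi(P)\pi_k$. The left side converges to $\lim_n\int\varphi(P)\,p_{q^n}$, where the step paths $q^n\leq\bar U_k$ approximate $U_k$.

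For fixed $K$, the derivative $p'=\e\tr\chi^2/K$ is bounded uniformly in $n$. Every limit point of $p_{q^n}$ is thus a function of $U_k$, and we conclude that $p_{q^n}\to\pi_k$ in $L^1$. The inequality follows by passing to the limit in Lemma \ref{LemConc}. Finally, the drift of the process $Z$ is bounded by $\sqrt K$, so its endpoint lies in a fixed ball with probability at least $1/2$. On this ball, the variance of $\tau$ under the tilted measure is bounded below. Hence $p_{q^n}$ is bounded away from one.
\end{proof}

\section{Cavity computation, part 2: the increment}\label{SecCav2}

Let $A_N$ be the optimized free energy (\ref{opt}) of the block system. We have
\begin{equation}\label{ASS}
\liminf_{N\to\infty}F_N^{\delta,K}\geq\frac1{N_0}\liminf_{N\to\infty}(A_{N+N_0}-A_N).
\end{equation}
Take a subsequence that achieves the lower limit on the right and along which the overlap array converges. We bound $A_{N+N_0}$ from below by using the parameters $\gamma^N$, for which the two penalties differ by $o(1)$.

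The larger system is obtained by filling $(1-\delta)\alpha_kN_0/K$ blocks of each species and adding $N_0\rho_s$ indices with each label. For a lower bound, we restrict it to the regular configurations and use (\ref{small}) to return to the old perturbation. Exceptional events of superpolynomially small probability do not matter, since the log-partition functions have polynomially bounded moments.

The new directions are asymptotically independent, and the cross terms between them vanish. In particular, $v_k\cdot M_{kk'}v_{k'}\to m_k\mathbf 1_{k=k'}$, so (\ref{add}) becomes
\[
f_s(a,b)=\frac12a\cdot(M_s+m)a-a\cdot b .
\]
The matrix of this quadratic form and the limiting covariance of the field $(a,b)$ are
\[
\mathcal A_s=\begin{pmatrix}M_s+m&-I\\-I&0\end{pmatrix},\qquad
Q_s=\begin{pmatrix}C&W\\W&Y\end{pmatrix},
\]
where $C,W,Y$ are the diagonal matrices given by (\ref{CWY}). We truncate $f_s$ from above and use (\ref{cav}), (\ref{incr}) and the additivity of $\Psi$. For every $T$, the right side of (\ref{ASS}) is then at least
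\begin{equation}\label{total}
(1-\delta)\sum_k\alpha_k\Bigl(\psi_{K,k}(U_k)+\frac12(\bar U_k+m_k)\Bigr)+\sum_s\rho_s\Psi(\min(f_s,T);Q_s).
\end{equation}
The diagonal value in (\ref{W2}) reads
\[
\bar W_k=(1-\delta)\Bigl(m_k+\bar U_k-\int U_k\pi_k\Bigr).
\]
By Lemma \ref{LemCrit}, the first sum in (\ref{total}) is therefore at least
\begin{equation}\label{first}
(1-\delta)\sum_k\alpha_kS_{K,k}(\pi_k)+\frac12\sum_k\alpha_k\bar W_k .
\end{equation}
To treat the second sum, we extend $\GG$ to all non-decreasing paths by Lemma \ref{LemG}.

\begin{lemma}\label{LemEnergy}
We have
\[
\frac12\sum_k\alpha_k\bar W_k+\lim_{T\to\infty}\sum_s\rho_s\Psi(\min(f_s,T);Q_s)\geq\GG(\pi)-L\delta .
\]
\end{lemma}
\begin{proof}
Fix $u$, and write $c,w,h$ for $\hat C(u),\hat W(u),\hat Y(u)$. By Lemma \ref{LemCrit}, $c$ is bounded away from zero. Let $\lambda=(1+w)/c$. Since $\widehat{A*B}=\hat A\hat B$, the identity (\ref{W1}) becomes
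\[
(\lambda-M_s)\hat P_s(u)=I .
\]
The pair $P_s$ is monotone, so $\hat P_s(u)\geq0$ and $\lambda-M_s>0$. The definition of $C_k$ is now exactly (\ref{stat}), which means that $\theta=w$ is the minimizer in (\ref{G}). Moreover, $M_s\hat P_sM_s=\lambda\hat P_s\lambda-\lambda-M_s$, and hence
\begin{equation}\label{hid}
h=\lambda^2c-\lambda-m,\qquad (h+m)c=w(1+w).
\end{equation}
The lower blocks of $I-\mathcal A_s\hat Q_s$ are diagonal, so they commute, and (\ref{hid}) gives
\[
\det(I-\mathcal A_s\hat Q_s)=\det\bigl((1+w)^2-hc-(M_s+m)c\bigr)=\det(I+w-\sqrt c\,M_s\sqrt c).
\]
We have shown that, for every $u$,
\begin{equation}\label{pointwise}
\sum_k\alpha_k\hat W_k-\sum_s\rho_s\log\det(I-\mathcal A_s\hat Q_s)=G(\hat C).
\end{equation}

Next, let $(a,b)$ be centred Gaussian with covariance $\hat Q_s(0)$. If we integrate $e^{f_s}$ in $b$ and use (\ref{hid}), we are left with the Lebesgue integral of a multiple of $\exp(-\frac12a\cdot(\lambda-M_s)a)$, which is finite. Thus the positivity condition of Lemma \ref{LemQ} holds.

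To apply that lemma, set all the paths to zero on $[0,\eps)$. This does not change their transforms on $[\eps,1]$. On $[0,\eps)$, the transform of a pair $A$ becomes $\hat A(0)+\int_0^\eps A$. By (\ref{prod}),
\[
(A*B)(u)=\hat A(0)B(u)+A(u)\hat B(0)+O(u),
\]
so these new values are multiplicative up to $O(\eps^2)$. All the functions above are smooth, and hence (\ref{pointwise}) holds on $[0,\eps)$ up to $O(\eps^2)$. This error contributes $O(\eps)$ to $\Tr$.

We take $\frac12\Tr$ of (\ref{pointwise}), use (\ref{Trhat}), and approximate the paths on $[\eps,1]$ by step paths. The convergence in Lemma \ref{LemQ} is uniform over these approximations, so we can let $\eps\downarrow0$ before $T\to\infty$. The left side in the lemma is then the limit of $\frac12\Tr G((1-\delta)c_{\pi^n})$ over step paths $\pi^n\to\pi$. By (\ref{C1}) and Lemma \ref{LemG}, this limit is within $L\delta$ of $\GG(\pi)$.
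\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
By (\ref{ASS}), (\ref{total}), (\ref{first}) and Lemma \ref{LemEnergy},
\[
\liminf_{N\to\infty}F_N^{\delta,K}\geq(1-\delta)\sum_k\alpha_kS_{K,k}(\pi_k)+\GG(\pi)-L\delta,
\]
where $\pi$ depends on $\delta$ and $K$. Given $\eps>0$, there is a finite set of step paths, with values less than one, that approximates every non-decreasing path in $[0,1]$ from below within $\eps$ in $L^1$. The functional $S_{K,k}$ is non-decreasing and $\GG$ is Lipschitz. At the cost of $L\eps$, we can therefore take each $\pi_k$ in this finite set, which does not depend on $\delta$ or $K$.

Let $K\to\infty$ using (\ref{Klim}), then $\delta\downarrow0$, and then $\eps\downarrow0$. By Lemma \ref{LemBlock}, we get $\liminf_NF_N(\nu)\geq\PP(\nu)$. Together with (\ref{upper}), this proves the theorem.
\end{proof}

\section{Removing the constraints}\label{SecCor}

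\begin{proof}[Proof of Theorem \ref{Th1}]
Split the configurations according to their empirical distributions $\nu$. There are polynomially many classes, and the class $\nu$ has mass $\exp(-\sum_kN_k\mathrm{KL}(\nu_k|\mu_k)+O(\log N))$. By concentration, the maximum over the classes commutes with the expectation up to $o(N)$. By Section \ref{SecRed}, $F_N(\nu)$ is asymptotically equicontinuous in $\nu$. We can thus restrict the maximum to a finite net of rational distributions with full support, and apply Theorem \ref{Th2}.
\end{proof}

For uniform Ising spins, the cube is covered by polynomially many copies of the balanced class, obtained by flipping signs. Their partition functions have the same law, so the supremum in Theorem \ref{Th1} is attained at the uniform distribution. For $J=O$, the minimizer in (\ref{G}) is $\theta_1=\theta_2=(\Delta-1)/2$, and we obtain (\ref{Haar}).

\begin{proof}[Proof of Corollary \ref{Cor}]
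Rounding the singular values and the spins to a fine finite set changes the Hamiltonian (\ref{H}) by a small multiple of $n$, uniformly over the configurations. By the Example, this proves the first statement, and also the second one for functions of the form (\ref{act}). For Ising spins, the free energy divided by $\beta$ is within $L/\beta$ of $n^{-1}\e\|J\|_{\infty\to1}$, which gives the third statement.

Let $g$ be bounded and continuous, and write $h=J\sigma$. Since $|h|^2\leq Ln$, at most $Ln/R^2$ coordinates of $h$ exceed $R$ in absolute value. We may therefore assume that $g$ is uniformly continuous. Let
\[
g_{b,R}(h)=\log\sum_{\tau\in b^{-1}\mathbb Z,\ |\tau|\leq R}\frac1{\sqrt{2\pi b}}\exp\Bigl(g(\tau)-\frac b2(h-\tau)^2\Bigr).
\]
Up to an additive constant, this function has the form (\ref{act}). Also, $g_{b,\infty}\to g$ uniformly as $b\to\infty$. It remains to show that, for fixed $b$, the free energies of $g_{b,R}$ and $g_{b,\infty}$ are asymptotically equal as $n\to\infty$ and then $R\to\infty$. We allow $L$ to depend on $b$. We have $g_{b,R}\uparrow g_{b,\infty}$ locally uniformly, and $g_{b,R}(h)\geq-L-b(|h|-R)_+^2$.

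Fix $0<\eta'<\eta$ and a set $A_0$ of $\lceil\eta n\rceil$ rows. Consider the sets $A$ obtained by adding at most $\eta'n$ rows to $A_0$, and let
\[
Z_A=\int\prod_{i\notin A}\mathbf 1\bigl(|h_i|\leq L/\sqrt{\eta'}\,\bigr)\,e^{g_{b,\infty}(h_i)}\,d\mu^{\otimes n}(\sigma).
\]
The partition function of $g_{b,\infty}$ is at most $e^{L\eta n}\sum_AZ_A$. On the other hand, for large $R$ and any $A$ with $Z_A>0$, Jensen's inequality bounds the log-partition function of $g_{b,R}$ from below by
\[
\log Z_A-L\eta n-bY_A^2,\qquad Y_A^2=\Bigl\la\sum_{i\in A}(|h_i|-R)_+^2\Bigr\ra_A,
\]
where $\la\cdot\ra_A$ is the Gibbs average associated with $Z_A$.

An independent uniform rotation of the rows in $A$ preserves the law of $J$ and does not affect $\la\cdot\ra_A$. As a function of this rotation, $Y_A$ is $L\sqrt n$-Lipschitz, and its mean square is at most $\eta n/4$ for large $R$. By concentration, $Y_A^2>\eta n$ has probability at most $e^{-\eta^2n/L}$. If $\eta'$ is small enough, a union bound shows that $Y_A^2\leq\eta n$ for all $A$ with high probability. The two free energies then differ by at most $L\eta+o(1)$, and letting $\eta\downarrow0$ finishes the proof.
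\end{proof}

\end{document}
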